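\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{q}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ho}{H^1_{\circ}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\arccosh}{arccosh}

\title{Thurston norms, $L^p$-norms, and short geodesics}
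\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Brock and Dunfield that, on the first cohomology of a closed hyperbolic $3$-manifold of small injectivity radius, the $L^2$-norm is at most a universal constant times $\sqrt{-\log\inj}$ times the Thurston norm. Han had proved this with a constant depending on the volume. More precisely, we express the squared $L^2$-norm of every class as an explicit sum over the short geodesics, up to a universal multiple of the squared Thurston norm. Cusps are allowed.

We then find the sharp dependence on the systole for every $L^p$-norm, including the best Lipschitz constant, and show that in dimensions four and higher this dependence disappears.
\end{abstract}

\section{Introduction}
A closed $3$-manifold $M$ carries at most one hyperbolic metric, so one can hope to estimate any quantity built from that metric in topological terms. A test case is $H^1(M;\R)$, where Hodge theory provides the $L^2$-norm and embedded surfaces provide the Thurston norm. Sharpening work of Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV}, Brock and Dunfield \cite{BD} showed that
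\[
\frac{\pi}{\sqrt{\vol(M)}}\|\cdot\|_{Th}\le\|\cdot\|_{L^2}\le\frac{10\pi}{\sqrt{\inj(M)}}\|\cdot\|_{Th}.
\]
They also found Dehn fillings on which the ratio of the two norms grows like $\sqrt{-\log\inj(M)}$, and suggested that no faster growth is possible. Han \cite[Theorem 1.1]{Han} confirmed this conjecture for manifolds of bounded volume: if $\vol(M)\le V$ and $\inj(M)\le 58/10^6$, then
\begin{equation}\label{eq han}
\|\cdot\|_{L^2}\le 2\sqrt{c(V)^2\pi^2+100\pi\log\Big(\frac{V}{\pi\inj(M)}+1\Big)}\;\|\cdot\|_{Th}.
\end{equation}
He also observed that the corresponding pointwise estimate fails for harmonic forms on Margulis tubes \cite[Appendix A]{Han}.

We prove the conjecture in full. All our manifolds are orientable and, unless we say otherwise, complete of finite volume. Let $\Ho(M)\subset H^1(M;\R)$ consist of the classes that vanish on every cusp; these are the classes with an $L^2$ harmonic representative (see \cite{HanCusp}). Let $\sys(M)$ be the length of the shortest closed geodesic, and let $\log^+=\max\{\log,0\}$. For closed $M$ we have $\Ho(M)=H^1(M;\R)$ and $\sys(M)=2\inj(M)$.

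\begin{restatable}{theorem}{thmMain}\label{thm main}
There is a universal constant $C$ such that every hyperbolic $3$-manifold $M$ satisfies
\[
\|\cdot\|_{L^2}\le\sqrt{6\log^+\frac1{\sys(M)}+C}\;\,\|\cdot\|_{Th}\quad\text{on }\Ho(M).
\]
This becomes false, already for closed manifolds, if $6$ is replaced by a number less than $6/\sqrt7=2.26\ldots$.
\end{restatable}

\noindent The coefficient of the logarithm in \eqref{eq han} is $400\pi$. In the cusped case the earlier bound \cite{HanCusp} involves $\sys(M)^{-1/2}$ and the diameters of the cusp tori.

Theorem \ref{thm main} comes from a two-sided formula which locates the growth class by class. Let $\G$ be the set of primitive closed geodesics $\gamma$ of length $\ell(\gamma)<0.05$, each taken with one orientation.

\begin{restatable}{theorem}{thmFormula}\label{thm formula}
There is a universal constant $C$ such that, for every hyperbolic $3$-manifold $M$ and every $\phi\in\Ho(M)$,
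\[
\bigg|\;\|\phi\|_{L^2}^2-\pi\sum_{\gamma\in\G}\frac{\phi(\gamma)^2}{\ell(\gamma)}\log\frac1{\ell(\gamma)}\;\bigg|\le C\|\phi\|_{Th}^2 .
\]
\end{restatable}

\noindent In particular $\|\phi\|_{L^2}\le \sqrt C\,\|\phi\|_{Th}$ whenever $\phi$ vanishes on $\G$. Han obtained a linear bound of this type for generic manifolds of volume at most $V$, with a constant depending on $V$ \cite[Section 4]{Han}.

Our main tool works for all exponents and in all dimensions $n\ge3$. Write $\|\phi\|_{L^p}$ for the infimum of the $L^p$-norms of the smooth closed forms representing $\phi$. On the Margulis tube around a short geodesic $\gamma$, let $z$ be the coordinate along $\gamma$. Define the \textbf{tube part} $\tau_\phi$ of $\phi$ to be $\frac{\phi(\gamma)}{\ell(\gamma)}dz$ on each such tube and $0$ elsewhere.

\begin{restatable}{theorem}{thmDecomp}\label{thm decomp}
Let $M$ be a hyperbolic $n$-manifold, $n\ge3$. Every $\phi\in\Ho(M)$ is represented by a smooth closed form $\beta$ such that
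\[
\|\beta-\tau_\phi\|_{L^p}\le C_n\|\phi\|_{L^1}\quad\text{for all }1\le p\le\infty,
\]
where $C_n$ depends only on $n$. Moreover,
$\|\tau_\phi\|_{L^p}\le\|\phi\|_{L^p}\le\|\tau_\phi\|_{L^p}+C_n\|\phi\|_{L^1}$.
\end{restatable}

\noindent In dimension three $\|\phi\|_{L^1}\le2\pi\|\phi\|_{Th}$, as in \cite{BD}. The role of $dz$ was recognized in \cite[Section 6]{BD}. The orthogonal splitting of a form on a tube into a multiple of $dz$ and an exact part $df$ is taken from \cite[Lemma 3.1]{Han}. Han bounds $f$ using the diameter of the boundary torus, and there the volume enters. We start instead from a representative of nearly minimal $L^1$-norm. After smoothing, the oscillation of $f$ on the boundary of the tube is bounded by that norm, however large the diameter is. We then truncate $f$ inside the tube and smooth again. No estimate on harmonic forms or minimal surfaces is needed.

Theorem \ref{thm decomp} shows that $p=2$ is the critical exponent in dimension three.

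\begin{restatable}{theorem}{thmLp}\label{thm Lp}
For $p\ne2$ there is a constant $C_p$ such that, for every hyperbolic $3$-manifold $M$ and every $\phi\in\Ho(M)$,
\[
\|\phi\|_{L^p}\le
\begin{cases}
C_p\|\phi\|_{Th}, & 1\le p<2,\\
C_p\big(1+\sys(M)^{\frac1p-\frac12}\big)\|\phi\|_{Th}, & 2<p\le\infty.
\end{cases}
\]
The exponent $\frac1p-\frac12$ is optimal.
\end{restatable}

For closed $M$ and integral $\phi$, the number $\lip_\phi=\|\phi\|_{L^\infty}$ is the least Lipschitz constant of a map $M\to\R/\Z$ representing $\phi$ \cite{DU}. The points maximally stretched by all optimal maps form a geodesic lamination $\Lambda(\phi)$ \cite{GK}. Rudd \cite{Rudd} gave a criterion, in terms of the Thurston norm, for the stretch lamination of a Dehn filling to consist of core curves. His constants depend on the cusped manifold being filled. The following criterion is uniform.

\begin{restatable}{theorem}{thmLip}\label{thm lip}
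There is a universal constant $C$ with the following property. If $M$ is a closed hyperbolic $3$-manifold and $\phi\in H^1(M;\Z)$ satisfies $\lip_\phi>C\|\phi\|_{Th}$, then
\[
\lip_\phi=\max_{\gamma\in\G}\frac{|\phi(\gamma)|}{\ell(\gamma)},
\]
and $\Lambda(\phi)$ is the union of the $\gamma\in\G$ attaining this maximum.
\end{restatable}

Connell and Wang \cite{CW} extended the Brock--Dunfield inequalities to higher dimensions, with the Gromov norm $\|\cdot\|_\Delta$ in place of the Thurston norm. Their upper bound depends on the injectivity radius. For classes of degree one on hyperbolic manifolds, this dependence can be removed.

\begin{restatable}{theorem}{thmHigh}\label{thm high}
Let $M$ be a closed hyperbolic $n$-manifold, $n\ge4$, and let $\phi\in H^1(M;\R)$ have Poincar\'e dual $\phi^*$. Then $\|\phi\|_{L^p}\le C_n\|\phi^*\|_\Delta$ for all $1\le p\le\infty$, where $C_n$ depends only on $n$.
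\end{restatable}

The constants in Theorems \ref{thm formula}--\ref{thm high} are computable in principle. The coefficient $6$ in Theorem \ref{thm main} uses a compactness argument, so the accompanying constant $C$ is not effective. We do not determine the best coefficient.

\begin{q}
Is $6/\sqrt7$ the infimum of the coefficients for which the inequality of Theorem \ref{thm main} holds?
\end{q}

Section \ref{sec prelim} collects facts about tubes and the Thurston norm. Section \ref{sec decomp} proves Theorems \ref{thm decomp} and \ref{thm formula}, and Section \ref{sec main} proves Theorem \ref{thm main}. The other exponents and dimensions are treated in Section \ref{sec Lp}.

\tableofcontents

\section{Preliminaries}\label{sec prelim}
Let $M=\Hy^n/\Gamma$ with $n\ge3$. The letter $C$ denotes positive constants that depend only on $n$ and may change from line to line.

\subsection{Closed forms on a Margulis tube}
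Put $M_{<\epsilon}=\{x:2\inj(x)<\epsilon\}$. Fix $\mu=\mu_n\le0.05$ such that $2\mu$ is smaller than the Margulis constant. For $n=3$ we take $\mu=0.05$, which is allowed by \cite{Mey}. In every dimension, $\G$ denotes the set of primitive closed geodesics shorter than $\mu$.

We recall the thick-thin decomposition \cite[Chapter D]{BP}. The set $M_{<\mu}$ has finitely many components $\T$. Each is a cusp neighborhood or the Margulis tube $\T_\gamma$ of some $\gamma\in\G$, and has the following properties.
\begin{enumerate}
\item[(T1)] The boundary $\partial\T$ is compact and connected, and $2\inj=\mu$ on it.
\item[(T2)] The component $\T^+$ of $M_{<2\mu}$ containing $\T$ has the same fundamental group as $\T$ and contains its open $\mu/2$-neighborhood. Distinct $\T$ give disjoint $\T^+$.
\end{enumerate}
Connectedness in (T1) uses $n\ge3$: the boundary of a tube is an $S^{n-2}$-bundle over the circle.

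Let $\gamma\in\G$ have length $\lambda$ and correspond to $g\in\Gamma$. In cylindrical coordinates about the axis of $g$, the metric is
\[
dr^2+\sinh^2r\,d\sigma^2+\cosh^2r\,dz^2,\qquad \sigma\in S^{n-2},
\]
and $g$ acts by $z\mapsto z+\lambda$ together with a rotation in $SO(n-1)$. The Killing field $Z=\partial_z$ commutes with $g$ and preserves $r$. We have
\[
|Z|=\cosh r,\qquad |dz|=\frac1{\cosh r},\qquad \nabla z=\frac{Z}{\cosh^2r}.
\]
In particular $z$ is harmonic. The tubes $\T_\gamma$ and $\T_\gamma^+$ are the subsets of $\Hy^n/\langle g\rangle$ where some nontrivial power of $g$ has displacement less than $\mu$ and $2\mu$, respectively. They are therefore invariant under the flow of $Z$, as is every \textbf{round tube} $\{r<R\}$. For a class $\phi$ we put $c_\gamma=\phi(\gamma)/\lambda$.

The case $p=2$ of the next lemma goes back to \cite[Section 6]{BD} and \cite[Lemma 3.1]{Han}.

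\begin{lem}\label{lem calib}
Let $U\subset M$ be $\T_\gamma$, $\T_\gamma^+$, or an embedded round tube about $\gamma$. If a smooth closed form $\omega$ represents $\phi$, then $\omega-c_\gamma dz$ is orthogonal to $dz$ in $L^2(U)$, and
\[
\|c_\gamma dz\|_{L^p(U)}\le\|\omega\|_{L^p(U)}\quad\text{for }1\le p\le\infty.
\]
\end{lem}
\begin{proof}
On $\Hy^n/\langle g\rangle$ write $\omega=c_\gamma dz+df$. Let $p<\infty$ and $w=\cosh^{-p}r$. The flow $\Phi_t$ of $Z$ preserves $U$, $w$ and the volume, so $\int_Uw\cdot(f\circ\Phi_t)$ is constant in $t$. Hence $\int_Uw\,df(Z)=0$. For $p=2$ this is the asserted orthogonality. In general, H\"older's inequality gives
\[
|c_\gamma|\int_Uw=\Big|\int_Uw\,\omega(Z)\Big|\le\int_U|\omega|\cosh^{1-p}r\le\|\omega\|_{L^p(U)}\Big(\int_Uw\Big)^{1-1/p},
\]
which is the required inequality. For $p=\infty$, integrate $\omega$ over $\gamma$.
\end{proof}

Let $b(R)$ be the volume of a ball of radius $R$ in $\Hy^{n-1}$. On a round tube of radius $R$, the $L^1$-norm of $c_\gamma dz$ is $|\phi(\gamma)|\,b(R)$. So if $\gamma_i\in\G$ have disjoint embedded round tubes of radii $R_i$, then
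\begin{equation}\label{eq tubes L1}
\sum_i|\phi(\gamma_i)|\,b(R_i)\le\|\phi\|_{L^1}.
\end{equation}

Now let $n=3$. An isometry with translation length $s$ and rotation angle $\theta$ moves a point at distance $r$ from its axis by a distance $d$, where
\begin{equation}\label{eq displacement}
\sinh^2\frac d2=\sinh^2\frac s2\,\cosh^2r+\sin^2\frac\theta2\,\sinh^2r.
\end{equation}
Thus $\T_\gamma$ and $\T_\gamma^+$ are round. We write $R_\gamma$ for the radius of $\T_\gamma$. The following lattice argument is classical; compare \cite{Mey}.

\begin{lem}\label{lem lattice}
Let $n=3$ and $\gamma\in\G$. There is $k\ne0$ such that
\[
\sinh\frac{d(x,g^kx)}2\le\cosh r(x)\,\sinh\sqrt{\pi\lambda/\sqrt3}\quad\text{for all }x\in\Hy^3.
\]
Consequently $\lambda\cosh^2R_\gamma\ge\mu^2/8$.
\end{lem}
\begin{proof}
Let $\theta_0$ be the rotation angle of $g$. The planar lattice spanned by $(\lambda,\theta_0)$ and $(0,2\pi)$ has covolume $2\pi\lambda$. So it contains a nonzero vector $(s,\theta)$ with $s^2+\theta^2\le4\pi\lambda/\sqrt3$. This is less than $4\pi^2$, so $s=k\lambda$ with $k\neq0$. Since $t\mapsto\sinh^2\sqrt t$ is superadditive,
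\[
\sinh^2\frac s2+\sin^2\frac\theta2\le\sinh^2\frac{\sqrt{s^2+\theta^2}}2,
\]
and \eqref{eq displacement} gives the first claim. For the second, take $r(x)=R_\gamma$. Then $d(x,g^kx)\ge\mu$, while $\sinh\sqrt{\pi\lambda/\sqrt3}\le1.4\sqrt\lambda$.
\end{proof}

\subsection{The Thurston norm}
For a compact oriented surface $S$, let $\chi_-(S)$ be the sum of $\max\{-\chi,0\}$ over its components. For $n=3$, the \textbf{Thurston norm} of an integral class is the least value of $\chi_-$ on a properly embedded dual surface. It extends to real classes by homogeneity and continuity. The \textbf{Gromov norm} of a real homology class is the infimum of $\sum|a_i|$ over the singular cycles $\sum a_i\sigma_i$ representing it.

The next lemma is known; for $n=3$ see \cite[Lemma 3.1 and Theorem 3.2]{BD} and \cite{HanCusp}. We recall a short proof.

\begin{lem}\label{lem L1}
If $M$ is closed, then $\|\phi\|_{L^1}\le C\|\phi^*\|_\Delta$. If $n=3$ and $\phi\in\Ho(M)$, then $\|\phi\|_{L^1}\le2\pi\|\phi\|_{Th}$.
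\end{lem}
\begin{proof}
Let $\sum a_i\sigma_i$ be a singular $(n-1)$-cycle dual to $\phi$. Straightening it gives a closed compactly supported current of mass at most $v_{n-1}\sum|a_i|$. Here $v_{n-1}<\infty$ is the supremum of the volumes of geodesic $(n-1)$-simplices, and $v_2=\pi$. De Rham's regularization \cite[\S15]{dR} averages this current over diffeomorphisms $C^1$-close to the identity. It produces a smooth closed $1$-form representing $\phi$ whose $L^1$-norm exceeds the mass by as little as we like. This proves the first claim.

For the second, we may assume that $\phi$ is integral. Take a norm-minimizing surface, cap off its inessential boundary curves, and discard disks and spheres. Since $\phi$ vanishes on the cusps, the remaining boundary curves can be joined in oppositely oriented pairs by annuli. We obtain a closed surface $S$ dual to $\phi$ with $\chi_-(S)=\|\phi\|_{Th}$. Its fundamental class has Gromov norm $2\chi_-(S)$, so the first paragraph applies.
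\end{proof}

For $n=3$ we have $b(R)=2\pi(\cosh R-1)$, and \eqref{eq tubes L1} becomes
\begin{equation}\label{eq tubes Th}
\sum_i|\phi(\gamma_i)|(\cosh R_i-1)\le\|\phi\|_{Th}.
\end{equation}
This yields a variant of \cite[Lemma 1.2]{Han}.

\begin{lem}\label{lem sum}
If $n=3$ and $\phi\in\Ho(M)$, then
\[
\sum_{\gamma\in\G}|\phi(\gamma)|\cosh R_\gamma\le C\|\phi\|_{Th}\qquad\text{and}\qquad\sum_{\gamma\in\G}\frac{|\phi(\gamma)|}{\sqrt{\ell(\gamma)}}\le C\|\phi\|_{Th}.
\]
\end{lem}
\begin{proof}
Apply \eqref{eq tubes Th} to the tubes $\T_\gamma^+$, whose radii are at least $R_\gamma+\mu/2$. Since $\cosh(R+\frac\mu2)-1\ge(\cosh\frac\mu2-1)\cosh R$, we get the first inequality. The second then follows from Lemma \ref{lem lattice}.
\end{proof}

\section{The proofs of Theorems \ref{thm decomp} and \ref{thm formula}}\label{sec decomp}
We begin with a standard smoothing operator. Put $\delta=\mu/10$. Fix a smooth function $\kappa\ge0$ on $[0,\infty)$ which is constant near $0$, supported in $[0,\delta)$, and normalized so that
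\[
Au(x)=\int_{\Hy^n}\kappa(d(x,y))\,u(y)\,dy
\]
fixes constants. The operator $A$ commutes with isometries. By the mean value property it fixes harmonic functions, so $Az=z$ for every axis.

Call a function $u$ on $\Hy^n$ a \textbf{primitive} of $\phi$ if $u(hx)=u(x)+\phi(h)$ for all $h\in\Gamma$. Then $du$ descends to $M$, and $Au$ is again a primitive of $\phi$.

\begin{lem}\label{lem smooth}
Let $u$ be locally Lipschitz on $\Hy^n$ and let $B=B(x,\delta)$. Then
\begin{equation}\label{eq smooth}
|dAu|(x)\le C\osc_Bu\qquad\text{and}\qquad|dAu|(x)\le C\int_B|du|.
\end{equation}
If $u$ is a primitive of $\phi$, then $\|dAu\|_{L^1(M)}\le C\|du\|_{L^1(M)}$.
\end{lem}
\begin{proof}
For every constant $a$ we have $dAu=dA(u-a)$, and hence $|dAu|(x)\le C\int_B|u-a|$. Take $a$ to be the mean of $u$ on $B$. The first inequality is then immediate, and the second is the $L^1$ Poincar\'e inequality on $B$. Finally, integrate the second inequality over a fundamental domain. By unfolding and the symmetry of $d(x,y)$, the right side integrates to $C\vol(B)\|du\|_{L^1(M)}$.
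\end{proof}

\thmDecomp*
\begin{proof}
Assume $\phi\ne0$. Then $\|\phi\|_{L^1}>0$, as one sees by integrating over a tubular family of loops on which $\phi$ is nonzero. Choose a smooth primitive $u$ of $\phi$ with
\[
m:=\|du\|_{L^1(M)}\le2\|\phi\|_{L^1}.
\]
For each component $\T$ of $M_{<\mu}$, write $u=cz+f$ on a lift of $\T^+$. Here $c=c_\gamma$ if $\T=\T_\gamma$, and the term $cz$ is absent if $\T$ is a cusp. The function $f$ descends to $\T^+$; for a cusp this is the hypothesis $\phi\in\Ho(M)$. Lemma \ref{lem calib} with $p=1$ gives
\begin{equation}\label{eq L1 parts}
\|\tau_\phi\|_{L^1}\le m,\qquad\int_{\T^+}|c\,dz|\le m,\qquad\int_{\T^+}|df|\le2m.
\end{equation}

\emph{Step 1: smoothing.} Let $u_1=Au$, so that $\|du_1\|_{L^1}\le Cm$. On the $4\delta$-neighborhood of $\T$ we have $u_1=cz+f_1$ with $f_1=Af$. We claim that
\begin{equation}\label{eq osc}
\osc_{\partial\T}f_1\le Cm.
\end{equation}
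Let $x_1,\dots,x_N$ be a maximal $\delta$-separated subset of $\partial\T$. By (T1) and (T2), the balls $B(x_j,2\delta)$ are embedded and lie in $\T^+$. No point lies in more than $C$ of them, because a ball of radius $2\delta$ in $\Hy^n$ contains at most $C$ points that are $\delta$-separated.

The balls $B(x_j,\delta)$ cover the connected set $\partial\T$. Their images under $f_1$ are therefore intervals whose union is an interval containing $f_1(\partial\T)$. Using \eqref{eq smooth} and \eqref{eq L1 parts}, we get
\[
\osc_{\partial\T}f_1\le\sum_j2\delta\sup_{B(x_j,\delta)}|df_1|\le C\sum_j\int_{B(x_j,2\delta)}|df|\le C\int_{\T^+}|df|\le Cm.
\]
This proves \eqref{eq osc}.

\emph{Step 2: truncation.} Let $[a_-,a_+]=f_1(\partial\T)$, and put
\[
f_2=\min\{\max\{f_1,a_-\},a_+\}\quad\text{on }\overline\T.
\]
Then $f_2=f_1$ on $\partial\T$, and $\osc_\T f_2\le Cm$ by \eqref{eq osc}. The function equal to $f_2-f_1$ on each $\T$ and to $0$ elsewhere is locally Lipschitz on $M$. Adding its lift to $u_1$ gives a primitive $u_2$ of $\phi$, equal to $cz+f_2$ on the chosen lift of $\T$. At almost every point, $du_2$ equals either $du_1$ or $\tau_\phi$. Therefore $\|du_2\|_{L^1}\le Cm$.

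\emph{Step 3: smoothing again.} Let $\beta=dAu_2$. This is a smooth closed form representing $\phi$, and
\[
\|\beta-\tau_\phi\|_{L^1}\le C\|du_2\|_{L^1}+\|\tau_\phi\|_{L^1}\le Cm.
\]
We now bound $\beta-\tau_\phi$ at a point $x\in M$.

Suppose first that $x\in\T$ and $d(x,\partial\T)\ge\delta$. Since $Az=z$, the form $\beta-\tau_\phi$ equals $dAf_2$ at $x$. By the first inequality in \eqref{eq smooth}, its norm is at most $C\osc_\T f_2\le Cm$.

At every other point $2\inj(x)\ge\mu-2\delta$, so $B(x,\delta)$ is embedded. The second inequality in \eqref{eq smooth} gives $|\beta|(x)\le C\|du_2\|_{L^1}\le Cm$. If $x$ lies in a tube $\T$, the same inequality applied to $cz=A(cz)$ gives $|\tau_\phi|(x)\le C\int_{\T^+}|c\,dz|\le Cm$. Otherwise $\tau_\phi$ vanishes at $x$.

Thus both the $L^1$-norm and the $L^\infty$-norm of $\beta-\tau_\phi$ are at most $Cm$, and hence so is every $L^p$-norm. The upper bound on $\|\phi\|_{L^p}$ follows from the triangle inequality. The lower bound is Lemma \ref{lem calib}, applied on the disjoint tubes $\T_\gamma$.
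\end{proof}

\thmFormula*
\begin{proof}
By Lemma \ref{lem calib}, every smooth $L^2$ representative $\omega$ of $\phi$ satisfies
\[
\|\omega\|_{L^2}^2=\|\tau_\phi\|_{L^2}^2+\|\omega-\tau_\phi\|_{L^2}^2.
\]
Theorem \ref{thm decomp} and Lemma \ref{lem L1} therefore give
\begin{equation}\label{eq pyth}
0\le\|\phi\|_{L^2}^2-\|\tau_\phi\|_{L^2}^2\le C\|\phi\|_{Th}^2.
\end{equation}
Put $V_\gamma=\ell(\gamma)\cosh^2R_\gamma$. The volume form on a tube is $\sinh r\cosh r\,dr\,d\sigma\,dz$, so
\[
\|\tau_\phi\|_{L^2}^2=2\pi\sum_{\gamma\in\G}\frac{\phi(\gamma)^2}{\ell(\gamma)}\log\cosh R_\gamma
=\pi\sum_{\gamma\in\G}\frac{\phi(\gamma)^2}{\ell(\gamma)}\Big(\log\frac1{\ell(\gamma)}+\log V_\gamma\Big).
\]
By Lemma \ref{lem lattice}, $V_\gamma\ge\mu^2/8$, and so $|\log V_\gamma|\le CV_\gamma$. Hence, by Lemma \ref{lem sum},
\[
\sum_{\gamma\in\G}\frac{\phi(\gamma)^2}{\ell(\gamma)}|\log V_\gamma|\le C\sum_{\gamma\in\G}\phi(\gamma)^2\cosh^2R_\gamma\le C\|\phi\|_{Th}^2.\qedhere
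\]
\end{proof}

\begin{rem}
By \eqref{eq pyth}, the harmonic representative $\alpha$ of $\phi$ satisfies $\|\alpha-\tau_\phi\|_{L^2}\le C\|\phi\|_{Th}$.
\end{rem}

\section{The proof of Theorem \ref{thm main}}\label{sec main}
In this section $n=3$. Theorem \ref{thm formula} and Lemma \ref{lem sum} already give
\[
\|\phi\|_{L^2}^2\le C\Big(1+\log^+\frac1{\sys(M)}\Big)\|\phi\|_{Th}^2,
\]
which is the conjecture of Brock and Dunfield. It remains to estimate the coefficient of the logarithm.

\subsection{Large disjoint tubes}
We use the following consequence of two published results.

\begin{theorem}\label{thm cusp}
In a complete orientable hyperbolic $3$-manifold, of finite or infinite volume, a maximal rank-two horocusp has boundary area at least $3.35$.
\end{theorem}
\noindent For finite volume this is due to Cao and Meyerhoff \cite[Proposition 5.8]{CM}. Agol \cite[Section 3]{Agol} showed that a maximal horocusp of volume less than $\pi$, that is, of boundary area less than $2\pi$, forces the volume of the manifold to be finite.

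We transfer this bound to tubes by a geometric limit. The proof of \cite[Lemma 3.1]{Agol} uses the same device in the opposite direction.

\begin{lem}\label{lem large tube}
There is a universal $\ell_0>0$ such that every $\gamma\in\G$ of length $\lambda<\ell_0$ has an embedded round tube of radius $\arccosh(0.73/\sqrt\lambda)$.
\end{lem}
\begin{proof}
Suppose there are counterexamples $\gamma_j\subset\Hy^3/\Gamma_j$ with lengths $\lambda_j\to0$, corresponding to $g_j\in\Gamma_j$. Let $R_j$ be the largest embedded radius, and let $W_j$ be the open $R_j$-neighborhood of the axis of $g_j$. Lemma \ref{lem lattice} gives $R_j\to\infty$. Distinct translates of $W_j$ are disjoint, and some translate $h_jW_j$ is tangent to $W_j$ at a point $o_j$. The flat torus $F_j=\partial W_j/\langle g_j\rangle$ has area
\[
2\pi\lambda_j\sinh R_j\cosh R_j<2\pi(0.73)^2<3.349.
\]

On the perpendicular from the axis through $o_j$, let $x_j$ and $y_j$ be the points with $r=R_j-1$ and $r=R_j+1$. Then $B(x_j,1)\subset W_j$ and $B(y_j,1)\subset h_jW_j$. No nontrivial power of $g_j$ preserves $h_jW_j$, so each such power moves $y_j$ by at least $2$. By \eqref{eq displacement}, it also moves $o_j$ and $x_j$ by a distance bounded below independently of $j$. Elements of $\Gamma_j\setminus\langle g_j\rangle$ move $x_j$ by at least $2$. So the injectivity radius at $x_j$ is bounded below. The meridian of $F_j$ has length $2\pi\sinh R_j\to\infty$, so the systole of $F_j$ is bounded below as well. Since the areas are bounded, the tori $F_j$ lie in a compact family.

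Conjugate so that $x_j$ and $o_j=o$ are independent of $j$. Then $W_j$ converges to a horoball $H$. After passing to a subsequence, $\Gamma_j$ converges geometrically to a discrete torsion-free group $\Gamma_\infty$ \cite[Section E.1]{BP}. The groups of screw motions about the axes act simply transitively on $\partial W_j$ and converge to the group of translations of $\partial H$. Along a further subsequence, $\langle g_j\rangle$ therefore converges to a rank-two parabolic group $P\subset\Gamma_\infty$, and $\partial H/P$ has area at most $3.349$.

If $h\in\Gamma_\infty$ and $hH\cap H\neq\emptyset$, then $h$ is a limit of elements of $\Gamma_j$ which do not move $W_j$ off itself. Hence $h\in P$, and $H/P$ embeds. Since $F_j$ has bounded diameter, we can multiply $h_j$ on the right by a power of $g_j$ so that $h_j^{-1}o$ stays at a bounded distance from $o$. A subsequence of $h_j$ then converges to some $h\in\Gamma_\infty$ with $hH$ tangent to $H$. Thus $H/P$ is a maximal horocusp, contradicting Theorem \ref{thm cusp}.
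\end{proof}

These tubes need not be pairwise disjoint. It turns out to be enough to keep one at full size and shrink the others.

\begin{prop}\label{prop packing}
If the universal constant $\ell_0$ is small enough, then every $\phi\in\Ho(M)$ satisfies
\[
\sum_{\gamma\in\G,\ \ell(\gamma)<\ell_0}\frac{\phi(\gamma)^2}{\ell(\gamma)}\le\frac6\pi\|\phi\|_{Th}^2.
\]
\end{prop}
\begin{proof}
Let $\gamma_i$ be the geodesics in the sum, with lengths $\lambda_i$. Put $a_i=|\phi(\gamma_i)|/\sqrt{\lambda_i}$, and number them so that $a_1$ is the largest. Define $\rho_i>\rho_i'$ by
\[
\cosh\rho_i=\frac{0.73}{\sqrt{\lambda_i}},\qquad\cosh\rho_i'=\frac12\cosh\rho_i.
\]
For $i\ne j$, let $D$ be the distance between $\gamma_i$ and $\gamma_j$. Choose lifts at distance $D$, and let $x$ be the point on the lift of $\gamma_i$ nearest to the lift of $\gamma_j$. Apply Lemma \ref{lem lattice} to $\gamma_j$. The resulting isometry carries the lift of $\gamma_i$ to a different lift, so it moves $x$ by at least $2\rho_i$, by Lemma \ref{lem large tube}. Hence
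\[
\sinh\rho_i\le\cosh D\,\sinh\sqrt{\pi\lambda_j/\sqrt3}.
\]
Since $0.73\sqrt{\pi/\sqrt3}<0.99$, for small $\ell_0$ this gives
\[
\cosh D\ge\frac{0.73}{\sqrt{\lambda_j}}\cosh\rho_i=2\cosh\rho_i\cosh\rho_j'\ge\cosh(\rho_i+\rho_j').
\]
So the tube of radius $\rho_1$ about $\gamma_1$ and the tubes of radii $\rho_j'$ about $\gamma_j$, $j\ge2$, are embedded and pairwise disjoint. For small $\ell_0$, inequality \eqref{eq tubes Th} now yields
\[
0.725\Big(a_1+\frac12\sum_{j\ge2}a_j\Big)\le\|\phi\|_{Th}.
\]
Finally,
\[
\sum_ia_i^2\le a_1^2+a_1\sum_{j\ge2}a_j\le\Big(a_1+\frac12\sum_{j\ge2}a_j\Big)^2,
\]
and $0.725^{-2}<1.903<6/\pi$.
\end{proof}

\subsection{Fillings of the three-chain link}
The next family is built like that of \cite[Theorem 1.4]{BD}, from a link for which the constant can be read off.

\begin{exa}\label{exa magic}
There are closed hyperbolic $3$-manifolds $M_k$, for large odd $k$, and classes $\phi_k\in H^1(M_k;\Z)$ with $\|\phi_k\|_{Th}\le k+2$, such that $\phi_k=\pm1$ on three geodesics of lengths
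\[
\lambda_1\sim\frac{\pi\sqrt7}{4k^2},\qquad\lambda_2\sim\lambda_3\sim\frac{\pi\sqrt7}{k^2},
\]
and $\sys(M_k)=\lambda_1$.
\end{exa}
\begin{proof}
Let $N$ be the complement of the alternating three-chain link, also called the magic manifold. It is the union of two ideal triangular prisms (see \cite[Section 6.8]{Th} and \cite{MP}). Each cusp torus is tiled by four triangles with sides $1,\sqrt2,\sqrt2$. At this scale it has area $\sqrt7$, the meridian $m_i$ has length $\sqrt2$, and the longitude $l_i$ has length $2\sqrt2$.

Orient the link so that all three linking numbers equal the same $e=\pm1$. Let $\psi_k\in H^1(N;\Z)$ take the values $k,1,1$ on $m_1,m_2,m_3$. Each link component bounds a disk punctured twice by the others, so $\|\psi_k\|_{Th}\le k+2$. We have $\psi_k(l_1)=2e$ and $\psi_k(l_2)=\psi_k(l_3)=e(k+1)$. For odd $k$, the class $\psi_k$ maps the homology of each cusp onto $\Z$, with kernels generated by
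\[
kl_1-2e\,m_1,\qquad l_2-e(k+1)m_2,\qquad l_3-e(k+1)m_3.
\]
Fill these slopes to get $M_k$. Then $\psi_k$ extends to a class $\phi_k$ that is $\pm1$ on the cores. Capping off a dual surface shows that $\|\phi_k\|_{Th}\le k+2$.

Let $L_i$ be the length of the $i$-th slope divided by the square root of the cusp area. Then $L_1^2\sim8k^2/\sqrt7$ and $L_2^2\sim L_3^2\sim2k^2/\sqrt7$. By Thurston's Dehn surgery theorem, for large $k$ the manifold $M_k$ is hyperbolic and the cores are its shortest geodesics. By \cite[Proposition 4.3]{NZ}, their lengths are asymptotic to $2\pi/L_i^2$.
\end{proof}

\thmMain*
\begin{proof}
Split the sum in Theorem \ref{thm formula} at $\ell_0$. By Lemma \ref{lem sum}, the geodesics with $\ell(\gamma)\ge\ell_0$ contribute at most $C\log(1/\ell_0)\|\phi\|_{Th}^2$. By Proposition \ref{prop packing}, the others contribute at most $6\log^+(1/\sys(M))\|\phi\|_{Th}^2$. This proves the inequality.

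In Example \ref{exa magic} we have $\pi\sum_i\lambda_i^{-1}\sim6k^2/\sqrt7$ and $\log\lambda_i\sim\log\sys(M_k)$. Theorem \ref{thm formula} then gives
\[
\liminf_{k\to\infty}\frac{\|\phi_k\|_{L^2}^2}{\|\phi_k\|_{Th}^2\log(1/\sys(M_k))}\ge\frac6{\sqrt7},
\]
which proves the last assertion.
\end{proof}

\begin{rem}
The proof allows $\sys(M)$ to be replaced by the length of the shortest closed geodesic on which $\phi$ is nonzero. Also, Gabai, Haraway, Meyerhoff, Thurston and Yarmola \cite[Theorem 1.2]{GHMTY} improved $3.35$ in Theorem \ref{thm cusp} to $2\sqrt3$. With this value, any number less than $(\sqrt3/\pi)^{1/2}$ can replace $0.73$ above, and so any number greater than $\pi^2/\sqrt3=5.69\ldots$ can replace $6$.
\end{rem}

\section{Other exponents, best Lipschitz maps, and higher dimensions}\label{sec Lp}
\subsection{The $L^p$-norms and stretch laminations}

\thmLp*
\begin{proof}
By Theorem \ref{thm decomp} and Lemma \ref{lem L1}, it suffices to bound $\|\tau_\phi\|_{L^p}$. For finite $p\ne2$,
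\begin{equation}\label{eq tau p}
\|\tau_\phi\|_{L^p}^p=2\pi\sum_{\gamma\in\G}|\phi(\gamma)|^p\,\ell(\gamma)^{1-p}\,\frac{\cosh^{2-p}R_\gamma-1}{2-p}.
\end{equation}
If $p<2$, Lemma \ref{lem lattice} gives
\[
\ell(\gamma)^{1-p}\cosh^{2-p}R_\gamma=V_\gamma^{1-p}\cosh^pR_\gamma\le C\cosh^pR_\gamma,
\]
and we apply the first inequality of Lemma \ref{lem sum}. If $2<p<\infty$, the last factor in \eqref{eq tau p} is at most $1/(p-2)$, and
\[
|\phi(\gamma)|^p\,\ell(\gamma)^{1-p}\le\Big(\frac{|\phi(\gamma)|}{\sqrt{\ell(\gamma)}}\Big)^p\sys(M)^{1-p/2}.
\]
Now apply the second inequality of Lemma \ref{lem sum}. That inequality also handles $p=\infty$, since $\|\tau_\phi\|_{L^\infty}=\max_\gamma|\phi(\gamma)|/\ell(\gamma)$.

In Example \ref{exa magic} the tube radii tend to infinity. So for $p>2$, the norm $\|\phi_k\|_{L^p}\ge\|\tau_{\phi_k}\|_{L^p}$ is at least a positive multiple of $\lambda_1^{1/p-1}$. On the other hand $\|\phi_k\|_{Th}\le C\lambda_1^{-1/2}$. Hence the exponent is optimal.
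\end{proof}

\thmLip*
\begin{proof}
Let $K=\|\tau_\phi\|_{L^\infty}=\max_\gamma|c_\gamma|$, and take $\beta$ from Theorem \ref{thm decomp}. Below, $C_1,C_2,\dots$ are universal constants. We have $K\le\lip_\phi\le K+C_1\|\phi\|_{Th}$.

If $R_\gamma\le2$, then $\ell(\gamma)$ is bounded below by Lemma \ref{lem lattice}, and so $|c_\gamma|\le C_2\|\phi\|_{Th}$ by Lemma \ref{lem sum}. If $R_\gamma>2$, write $\beta=c_\gamma dz+df_\gamma$ on $\T_\gamma$, with $f_\gamma$ vanishing at a point of $\gamma$. Since $|df_\gamma|\le C_1\|\phi\|_{Th}$, we have $|f_\gamma|\le3C_1\|\phi\|_{Th}$ on $\{r\le2\}$. Fix a smooth function $\eta(r)$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and put
\[
\beta'=\beta-\sum_{R_\gamma>2}d(\eta f_\gamma).
\]
On the part $\{r\le1\}$ of each of these tubes, $|\beta'|=|c_\gamma|/\cosh r$. Everywhere else,
\[
|\beta'|\le\frac K{\cosh1}+C_3\|\phi\|_{Th}.
\]
If $\lip_\phi/\|\phi\|_{Th}$ exceeds a suitable universal constant, then this last bound and $C_2\|\phi\|_{Th}$ are both less than $K$. In that case $|\beta'|$ has maximum $K$, attained exactly on the geodesics with $|c_\gamma|=K$.

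So $\lip_\phi=K$, the circle-valued primitive of $\beta'$ is optimal, and $\Lambda(\phi)$ is contained in the union of these geodesics. Conversely, a $K$-Lipschitz map representing $\phi$ must stretch each of them by exactly $K$ along its whole length.
\end{proof}

\subsection{Dimensions four and higher}
In higher dimensions the tubes are so wide that the tube part is itself bounded by the $L^1$-norm.

\thmHigh*
\begin{proof}
Let $\gamma\in\G$ have length $\lambda$ and correspond to $g\in\Gamma$. Let $\rho\ge\mu/2$ be the distance from $\gamma$ to $\partial\T_\gamma^+$, so that the round tube of radius $\rho$ is embedded. The rotational part of $g$ has $s=\lfloor(n-1)/2\rfloor$ angles. Put $Q=\lceil2\pi\cosh\rho/\mu\rceil$. By Dirichlet's approximation theorem there is $1\le k\le Q^s$ such that all the angles of $g^k$ are within $2\pi/Q$ of $2\pi\Z$.

A point over $\partial\T_\gamma^+$ at distance $\rho$ from the axis is moved by at least $2\mu$ under $g^k$. Therefore
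\[
2\mu\le k\lambda\cosh\rho+\frac{2\pi}Q\sinh\rho\le Q^s\lambda\cosh\rho+\mu,
\]
which gives $\lambda\cosh^{s+1}\rho\ge1/C$. For $n\ge4$ we have $s+1\le n-2$. Also $\cosh^{n-2}\rho\le C\,b(\rho)$, because $\rho\ge\mu/2$. Hence $1/\lambda\le C\,b(\rho)$, and \eqref{eq tubes L1} gives
\[
|c_\gamma|\le C|\phi(\gamma)|\,b(\rho)\le C\|\phi\|_{L^1}.
\]
Thus $\|\tau_\phi\|_{L^\infty}\le C\|\phi\|_{L^1}$. Since $\|\tau_\phi\|_{L^1}\le\|\phi\|_{L^1}$, we get $\|\tau_\phi\|_{L^p}\le C\|\phi\|_{L^1}$ for every $p$. Theorem \ref{thm decomp} and Lemma \ref{lem L1} finish the proof.
\end{proof}

\begin{thebibliography}{GHMTY}
\bibitem[Ago]{Agol} I. Agol, \emph{Bounds on exceptional Dehn filling II}, Geom. Topol. 14 (2010), 1921--1940; arXiv:0803.3088.
\bibitem[BD]{BD} J. Brock and N. Dunfield, \emph{Norms on the cohomology of hyperbolic 3-manifolds}, Invent. Math. 210 (2017), 531--558.
\bibitem[BP]{BP} R. Benedetti and C. Petronio, \emph{Lectures on hyperbolic geometry}, Springer, 1992.
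\bibitem[B\c{S}V]{BSV} N. Bergeron, M. H. \c{S}eng\"un and A. Venkatesh, \emph{Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. 165 (2016), 1629--1693.
\bibitem[CM]{CM} C. Cao and R. Meyerhoff, \emph{The orientable cusped hyperbolic 3-manifolds of minimum volume}, Invent. Math. 146 (2001), 451--478.
\bibitem[CW]{CW} C. Connell and S. Wang, \emph{Homological norms on nonpositively curved manifolds}, Comment. Math. Helv. 97 (2022), 801--825.
\bibitem[dR]{dR} G. de Rham, \emph{Differentiable manifolds}, Springer, 1984.
\bibitem[DU]{DU} G. Daskalopoulos and K. Uhlenbeck, \emph{Transverse measures and best Lipschitz and least gradient maps}, J. Differential Geom. 127 (2024).
\bibitem[GHMTY]{GHMTY} D. Gabai, R. Haraway, R. Meyerhoff, N. Thurston and A. Yarmola, \emph{Hyperbolic 3-manifolds of low cusp volume}, arXiv:2109.14570.
\bibitem[GK]{GK} F. Gu\'eritaud and F. Kassel, \emph{Maximally stretched laminations on geometrically finite hyperbolic manifolds}, Geom. Topol. 21 (2017), 693--840.
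\bibitem[Han23]{Han} X. H. Han, \emph{Thurston norms, $L^2$-norms, geodesic laminations, and Lipschitz maps}, arXiv:2310.18093.
\bibitem[Han24]{HanCusp} X. H. Han, \emph{Harmonic forms, minimal surfaces, and norms on cohomology of hyperbolic 3-manifolds}, Int. Math. Res. Not. (2024); arXiv:2011.14457.
\bibitem[Mey]{Mey} R. Meyerhoff, \emph{A lower bound for the volume of hyperbolic 3-manifolds}, Canad. J. Math. 39 (1987), 1038--1056.
\bibitem[MP]{MP} B. Martelli and C. Petronio, \emph{Dehn filling of the ``magic'' 3-manifold}, Comm. Anal. Geom. 14 (2006), 969--1026.
\bibitem[NZ]{NZ} W. Neumann and D. Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology 24 (1985), 307--332.
\bibitem[Rud]{Rudd} C. G. Rudd, \emph{Stretch laminations and hyperbolic Dehn surgery}, arXiv:2308.16850.
\bibitem[Thu]{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.
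\end{thebibliography}

\end{document}
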